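\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\BC}{\mathbb{C}}\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CJ}{\mathcal{J}}\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}\newcommand{\CO}{\mathcal{O}}\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\bA}{\mathsf{A}}\newcommand{\bC}{\mathsf{C}}\newcommand{\bG}{\mathsf{G}}
\newcommand{\bH}{\mathsf{H}}\newcommand{\bK}{\mathsf{K}}\newcommand{\bL}{\mathsf{L}}
\newcommand{\bS}{\mathsf{S}}\newcommand{\bT}{\mathsf{T}}\newcommand{\bY}{\mathsf{Y}}
\newcommand{\bZ}{\mathsf{Z}}\newcommand{\bh}{\mathsf{h}}
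\newcommand{\Mbar}{\overline{M}}\newcommand{\mgn}{\overline{M}_{g,n}}
\newcommand{\QMod}{\mathsf{QMod}}\newcommand{\Dq}{\mathsf{D}_q}\newcommand{\DQ}{\mathsf{D}_Q}
\newcommand{\one}{\mathsf{1}}\newcommand{\pt}{\mathsf{p}}\newcommand{\fd}{\mathfrak{d}}
\newcommand{\degm}{\underline{\deg}}\newcommand{\ev}{\operatorname{ev}}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}

\begin{document}
\title{Gromov--Witten classes of K3 surfaces in every divisibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reduced Gromov--Witten classes of an elliptic K3 surface, in degree $m$ over the base, define series in the homology of the moduli space of stable maps to $\BP^1$. We prove that these series are weakly holomorphic quasimodular forms of level $m$ and satisfy a holomorphic anomaly equation, for every $m$, every genus and all insertions. The case $m=1$ is the cycle-valued conjecture of Oberdieck and Pixton. Integration gives the conjectures of Maulik--Pandharipande--Thomas and of Bae--Buelles in every divisibility. The results extend to arbitrary curve classes and to fibrations without a section.
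\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
Let $\pi\colon S\to\BP^1$ be a projective elliptic K3 surface with section class $B$ and fiber class $F$. A curve class $\beta$ with $\lan\beta,F\ran=m\geq1$ gives a morphism $\pi\colon\mgn(S,\beta)\to\mgn(\BP^1,m)$. For $\gamma=\gamma_1\boxtimes\dots\boxtimes\gamma_n\in H^*(S^n)$ we push forward the reduced virtual class,
\[\bK_{g,\beta}(\gamma)=\pi_*\Big(\prod_i\ev_i^*(\gamma_i)\cap[\mgn(S,\beta)]^{red}\Big)\in H_*\big(\mgn(\BP^1,m)\big),\]
and form the series
\[\bK_{g,m}(\gamma)=\sum_{h\geq0}\bK_{g,mB+hF}(\gamma)\,q^{h-m}.\]
Homology is taken with complex coefficients. The descendent potentials of $S$ are the integrals of monomials in the cotangent classes $\psi_i$ over these series.

\subsection{Quasimodularity}
Put $W=B+F$ and let $U\subset H^2(S)$ be the span of $F$ and $W$. Let $\one$ be the unit and $\pt$ the point class. The modified degree $\degm$ equals $0$ on $\one$ and $F$, equals $1$ on $U^\perp$, and equals $2$ on $W$ and $\pt$. It is extended additively to tensors. Write $\QMod(\Gamma)$ for the ring of quasimodular forms of a congruence subgroup $\Gamma$, and $\Delta(q)=q\prod_{n\geq1}(1-q^n)^{24}$.

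\begin{theorem}\label{thm:qmod}
For all $m\geq1$, $g\geq0$ and $\degm$-homogeneous $\gamma$,
\[\bK_{g,m}(\gamma)\in H_*\big(\mgn(\BP^1,m)\big)\otimes\frac1{\Delta(q)^m}\QMod(\Gamma_0(m)),\]
and the series has weight $2g-12+\degm(\gamma)$.
\end{theorem}

The pole order is optimal, since the genus $0$ covers of the section contribute $m^{-3}q^{-m}$.

\subsection{Holomorphic anomaly equation}
A quasimodular form is a polynomial in $C_2=-E_2/24$ with modular coefficients. We write $\partial=d/dC_2$. The formula for $\partial\bK_{g,m}$ uses the following notation.
\begin{itemize}
\item $\bK^{vir}_g(\gamma)$ is defined like $\bK_{g,\beta}(\gamma)$, using the ordinary virtual class for $\beta=0$. That class is $[\Mbar_{0,n}\times S]$ in genus $0$, is $c_2(S)\cap[\Mbar_{1,n}\times S]$ in genus $1$, and vanishes in higher genus.
\item $\bG$ acts on classes with two extra markings. It is the Gysin pullback along the diagonal of $\BP^1$ at these markings, followed by pushforward along the map that glues them.
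\item $P=\pi^*\pi_*$, and $P_i$ is $P$ acting on the $i$-th factor.
\item For $e\in U^\perp$ let $t_e(D)=\lan D,F\ran e-\lan D,e\ran F$ on $H^2(S)$, and $t_e=0$ on $H^0$ and $H^4$. Let $t_e$ act on tensors as a derivation, and put $\bT=\sum_at_{e_a}t_{e^a}$ for dual bases of $U^\perp$.
\end{itemize}
Define
\begin{align}
\bH_{g,m}(\gamma)={}&\bG\,\bK_{g-1,m}(\gamma,\one,\one)
+2\sum_{\substack{g=g_1+g_2\\\{1,\dots,n\}=I_1\sqcup I_2}}\bG\big(\bK_{g_1,m}(\gamma_{I_1},\one)\boxtimes\bK^{vir}_{g_2}(\gamma_{I_2},\one)\big)\label{eq:H}\\
&-2\sum_{i=1}^n\psi_i\,\bK_{g,m}(P_i\gamma)-\frac1m\bK_{g,m}(\bT\gamma).\nonumber
\end{align}
When $\bT$ is expanded, the last term becomes the two terms with coefficients $20/m$ and $-2/m$ in \cite[Section 0.2]{BB}.

\begin{theorem}\label{thm:hae}
For all $m\geq1$, $g\geq0$ and $\gamma$, we have $\partial\bK_{g,m}(\gamma)=\bH_{g,m}(\gamma)$.
\end{theorem}

The section is only needed for the group $\Gamma_0(m)$. Let $\pi\colon S\to\BP^1$ be any genus one fibration on a projective K3 surface, and let $\beta_0\in\operatorname{Pic}(S)$ satisfy $\lan\beta_0,F\ran=m\geq1$. Put
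\begin{equation}\label{eq:general}
W=\frac{\beta_0}m-\frac{\beta_0^2}{2m^2}F,\qquad
\bK_{g,m}(\gamma)=\sum_{\beta\in\beta_0+\BZ F}\bK_{g,\beta}(\gamma)\,q^{\beta^2/2m},
\end{equation}
and define $U$, $\degm$ and $\bH_{g,m}$ with this $W$. The previous definitions are the case $\beta_0=mB$.

\begin{theorem}\label{thm:general}
Theorems~\ref{thm:qmod} and~\ref{thm:hae} hold for the series \eqref{eq:general}, with $\Gamma(m)$ in place of $\Gamma_0(m)$.
\end{theorem}

All statements are in homology. We do not address their lift to Chow groups.

\subsection{Earlier work and the multiple cover formula}
Maulik, Pandharipande and Thomas \cite{MPT} proved quasimodularity of the descendent potentials for $m=1$ and conjectured it with level structure for all $m$. Oberdieck and Pixton \cite[Section 0.6]{OPi18} conjectured Theorems~\ref{thm:qmod} and~\ref{thm:hae} for $m=1$, and proved the anomaly equation after integration against tautological classes. Bae and Buelles \cite{BB} found the numerical anomaly equation for general $m$ and proved both numerical statements for $m=2$. Integrating our theorems gives their results for all $m$.

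Bae and Buelles also deduced the numerical statements from the multiple cover formula conjectured in \cite{OPa16}. Oberdieck and Pandharipande \cite{OPa26} have since reduced that formula to a relative GW/PT correspondence in families. Our proof uses neither. Even in its cycle-valued form, the multiple cover formula concerns only the images of our classes in $\mgn$, and it gives no information for $m=1$.

\subsection{Plan of the paper}
Section~\ref{sec:forms} contains two lemmas on Jacobi forms. In Section~\ref{sec:hae} we reduce the theorems to unit insertions. The use of monodromy and diagonal insertions to reach vanishing cohomology follows \cite{ABPZ}; for monodromy on K3 surfaces see also \cite{Bu}. In Section~\ref{sec:R} we lift the numerical results of \cite{OPi19} on a rational elliptic surface to $\mgn$. Here we use Teleman's theorem, as Milanov, Ruan and Shen did for elliptic orbifold lines \cite{MRS}.

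In Section~\ref{sec:rel} we glue two rational elliptic surfaces along a fiber, integrate over the translations of that fiber, and prove an anomaly equation for the result. This rests on a cycle-valued form of the relative versus absolute correspondence of \cite{MP06}. In Section~\ref{sec:deg} we identify the glued series with a sum of reduced classes of different divisibilities. The degeneration was used for primitive classes in \cite{MPT}, and torsion points play a related role for abelian surfaces in \cite{BC}. The proofs are completed in Section~\ref{sec:proof}, and Section~\ref{sec:ex} gives an example.

\section{Quasimodular forms and Jacobi forms}\label{sec:forms}
The operator $\Dq=q\,d/dq$ preserves $\Delta^{-m}\QMod(\Gamma)$, and $[\partial,\Dq]=-2k$ in weight $k$.

Let $\Lambda=E_8(-1)^{\oplus\ell}$ with $\ell\in\{1,2\}$. For $z\in\Lambda\otimes\BC$ put $\zeta^v=e^{2\pi i\lan z,v\ran}$, and let $q=e^{2\pi i\tau}$. We call a series $f=\sum a(k,v)q^k\zeta^v\in\BC[\Lambda]((q^{1/2}))$ \emph{elliptic of index} $m\geq1$ if $a(k,v)$ depends only on $v$ modulo $m$ and on $2mk+v^2$. Equivalently,
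\[f=\sum_{v\in\Lambda/m\Lambda}h_v\,\theta_{m,v},\qquad
\theta_{m,v}=\sum_{x\in v+m\Lambda}q^{-x^2/2m}\zeta^x,\qquad
h_v=\sum_ka(k,v)\,q^{k+v^2/2m}.\]
The $h_v$ are the \emph{theta coefficients} of $f$. Elliptic of index $0$ means independent of $z$, and then $f$ is its own theta coefficient.

Let $\mathsf{QJac}_m$ be the space of quasi-Jacobi forms of index $m$ for $\Lambda$. Put $\CA_m=\Delta^{\ell m/2}\mathsf{QJac}_m[\Delta^{-1}]$, and let $\CJ_m\subset\CA_m$ be the subspace of elliptic elements. We use the following facts from \cite[Section 1.3]{OPi19}. Elements of $\CA_m$ are holomorphic in $(\tau,z)$. The ring $\bigoplus_m\CA_m$ is graded by weight and carries the derivation $\partial=d/dC_2$. The space $\CJ_m$ consists of the polynomials in $C_2$ whose coefficients are weak Jacobi forms times powers $\Delta^{\ell m/2+j}$, $j\in\BZ$.

\begin{lemma}\label{lem:divide}
Let $\fd\in\CJ_M$ and $\tilde f\in\CA_{m+M}$ have pure weight. Assume that $\partial\fd=0$ and that $\fd(\tau,\cdot)\not\equiv0$ for every $\tau\in\BH$. Put $f=\tilde f/\fd$. If every $\partial^jf$ is an elliptic series of index $m$, then $f\in\CJ_m$.
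\end{lemma}
\begin{proof}
In the theta bases, multiplication by $\fd$ is a matrix whose entries converge for $0<|q|<1$. This matrix is injective at every $\tau$. It sends the theta coefficients of $f$ to those of $\tilde f$, which converge. By Cramer's rule the theta coefficients of $f$ are meromorphic on the unit disc, in a root of $q$, with no pole outside $q=0$. Thus $f$ is holomorphic, and so is each $\partial^jf$.

Write $\tilde f=\sum\tilde f_jC_2^j$. The quotient $\tilde f_j/\fd$ transforms as a Jacobi form. It is a $\BC[C_2]$-linear combination of the $\partial^if$, so it is holomorphic and has the required Fourier expansion.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $\ell=2$ and $m\geq1$, and let $f\in\CJ_m$ have weight $k$. Assume that all theta coefficients of all $\partial^jf$ are $O(q^{-m})$.
\begin{enumerate}[label=(\roman*)]
\item Each $h_v$ lies in $\Delta^{-m}\QMod(\Gamma(m))$ and has weight $k-8$. The theta coefficients of $\partial f$ are the $\partial h_v$.
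\item If $v^2\equiv0\bmod 2m$ and $h_{av}=h_v$ for all $a$ prime to $m$, then $h_v\in\Delta^{-m}\QMod(\Gamma_0(m))$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\theta_{m,v}$ transform with weight $8$ in a Weil representation of $\mathrm{SL}_2(\BZ)$. A matrix in $\Gamma_0(m)$ with first row $(a,b)$ sends $\theta_{m,v}$ to $e^{-\pi i ab v^2/m}\theta_{m,av}$, see \cite{Sch}. There is no character, because $\theta_{m,0}(\tau,z)=\theta_{1,0}(m\tau,mz)$. Applying this to each coefficient of $f$ as a polynomial in $C_2$ gives the transformation laws. The span of the theta coefficients of a Jacobi form is stable under $\mathrm{SL}_2(\BZ)$, so the assumption bounds the poles at every cusp.
\end{proof}

\section{Holomorphic anomaly equation}\label{sec:hae}
We work in the setting of \eqref{eq:general} and drop $m$ from the notation. Over a reducible domain the reduced class splits as $red\boxtimes vir+vir\boxtimes red$ \cite[Section 7.3]{MPT}, and the ordinary class vanishes for $\beta\neq0$. So a term that splits off a nonzero fiber class is zero. In particular, the cotangent classes of $\mgn(S,\beta)$ and of $\mgn(\BP^1,m)$ act in the same way on the reduced class.

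\subsection{Monodromy}
\begin{lemma}\label{lem:mon}
Let $(S,F,\beta)$ and $(S',F',\beta')$ be as above. Let $\varphi\colon H^2(S,\BZ)\to H^2(S',\BZ)$ be an isometry with $\varphi(F)=F'$ and $\varphi(\beta)=\beta'$ that preserves the orientation of positive three-planes. Then $\bK_{g,\beta'}(\varphi\gamma)=\bK_{g,\beta}(\gamma)$.
\end{lemma}
\begin{proof}
Let $N$ be the saturation of the lattice spanned by $F$ and $\beta$. It has signature $(1,1)$. Since $H^1(\CO(F))=0$, the fibration follows every small deformation on which $N$ stays algebraic. We may therefore assume that both Picard lattices are $N$.

No root of $N$ is orthogonal to $F$, so $F$ lies in the closure of a unique Weyl chamber, and $\varphi$ matches the ample cones. By the orientation condition the two periods lie in the same component of the period domain of $N^\perp$. Join them by a path along which the Picard lattice is $N$, and apply the Torelli theorem and deformation invariance. The coordinate on the base is irrelevant because $\mathrm{PGL}_2(\BC)$ is connected.
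\end{proof}

The lattice $N^\perp$ has a hyperbolic plane as a summand. This has two consequences. First, the orientation condition can be dropped for unit insertions, since $-1$ on that plane reverses the orientation. Second, for $S=S'$ the isometries of the lemma form a finite index subgroup of $\mathrm O(N^\perp)$ containing a reflection. By Borel density, $\bK_g$ is invariant under the complex group $\mathrm O(U^\perp)$. Hence so is $\bH_g$.

\subsection{Divisor equation}
Let $p$ forget the last marking. For $D\in H^2(S)$ put $\nabla_D=\lan D,F\ran\Dq+m\lan D,W\ran$, so that $p_*\bK_g(\gamma,D)=\nabla_D\bK_g(\gamma)$. The next lemma is the cycle-valued form of a compatibility noted in \cite{OPi18,BB}.

\begin{lemma}\label{lem:div}
With $k=2g-12+\degm(\gamma)$,
\[p_*\bH_g(\gamma,D)=\nabla_D\bH_g(\gamma)-2k\lan D,F\ran\bK_g(\gamma).\]
\end{lemma}
\begin{proof}
Let $e$ be the projection of $D$ to $U^\perp$. The difference $p_*\bH_g(\gamma,D)-\nabla_D\bH_g(\gamma)$ has four sources.
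\begin{enumerate}[label=(\roman*)]
\item The factor $\bK_0^{vir}(\gamma_i,D,\one)$ becomes unstable and contributes $2\bK_g(\dots,P(D\gamma_i),\dots)$.
\item The comparison of $\psi_i$ with $p^*\psi_i$ contributes $-2\bK_g(\dots,D\,P\gamma_i,\dots)$.
\item The term with $\psi_{n+1}$ contributes $-2(2g-2+n)\lan D,F\ran\bK_g(\gamma)$.
\item We have
\[\bT(\gamma\boxtimes D)=\bT\gamma\boxtimes D+2\sum_at_{e_a}\gamma\boxtimes t_{e^a}D-20\lan D,F\ran\,\gamma\boxtimes F,\]
so the last term of \eqref{eq:H} contributes $2\bK_g(t_e\gamma)+20\lan D,F\ran\bK_g(\gamma)$.
\end{enumerate}
Evaluating on $\one$, $F$, $U^\perp$, $W$ and $\pt$ gives $[P,D\cup]=\lan D,F\ran(1-\degm)-t_e$. The terms with $t_e$ therefore cancel, and the others add up to $-2k\lan D,F\ran\bK_g(\gamma)$.
\end{proof}

\subsection{Reduction to unit insertions}
Let $\CM_I$ be the moduli space of stable maps to $\BP^1$ with possibly disconnected domain and markings $I$. Its homology means the product over all topological types. The genus of a disconnected curve is given by $2g-2=\sum(2g_i-2)$.

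Let $\bK^\bullet(\gamma)$ be the class on $\CM_I$ for which one connected component has degree $m$ and carries $\bK$, while all others have degree zero and carry $\bK^{vir}$. Consider the equation
\begin{equation}\label{eq:disc}
\partial\bK^\bullet(\gamma)=\bG\,\bK^\bullet(\gamma,\one,\one)-2\sum_i\psi_i\bK^\bullet(P_i\gamma).
\end{equation}
On connected domains it is the equation of Theorem~\ref{thm:hae} without the term $\bT$.

\begin{proposition}\label{prop:reduce}
Let $\Gamma$ be a congruence subgroup. Assume that for any number of unit insertions, $\bK^\bullet(\one,\dots,\one)$ has coefficients of weight $2g-12$ in $\Delta^{-m}\QMod(\Gamma)$ and satisfies \eqref{eq:disc}. Then Theorems~\ref{thm:qmod} and~\ref{thm:hae} hold, with the group $\Gamma$, for all $\gamma$.
\end{proposition}
\begin{proof}
Call a tensor \emph{good} if both conclusions hold for it in every genus.

\emph{Step 1: diagonals.} Let $\xi$ glue two markings $a,b$ of a prestable curve. Gysin pullback along $\xi$, followed by pushforward to $\CM_{I\sqcup\{a,b\}}$, defines an operator $\mathsf{cut}$. The splitting property gives $\mathsf{cut}\,\bK^\bullet(\gamma)=\bK^\bullet(\gamma,\Delta_S)$, where $\Delta_S$ is the diagonal. Indeed, a node that becomes a smooth point when the map to $\BP^1$ is stabilized splits off a nonzero fiber class, and contributes zero.

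The fiber product of $\xi$ with itself consists of the locus with two distinct nodes and of two copies of the source of $\xi$. Each copy has excess class $-\psi_a-\psi_b$. With $\Delta_{\BP^1}=\one\boxtimes F+F\boxtimes\one$ this gives
\[\mathsf{cut}\,\bG\,\bK^\bullet(\gamma,\one,\one)=\bG\,\bK^\bullet(\gamma,\Delta_S,\one,\one)-2(\psi_a+\psi_b)\bK^\bullet(\gamma,\Delta_{\BP^1}).\]
Since $P_a\Delta_S=P_b\Delta_S=\Delta_{\BP^1}$, equation \eqref{eq:disc} passes from $\gamma$ to $\gamma\boxtimes\Delta_S$. So does quasimodularity, with the correct weight since $\degm(\Delta_S)=2$.

\emph{Step 2: points and fibers.} The difference of the two sides of \eqref{eq:disc} is a sum over the connected components of the domain. It vanishes on a genus one component of degree zero with one marking. Indeed, $\bG\,\bK_0^{vir}(\gamma,\one,\one)$ and $2\psi_1\bK_1^{vir}(P\gamma)$ both equal $2\lan\gamma,F\ran$ times the class of a point.

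Choose some of the diagonal insertions. Restrict to domains on which the second marking of each chosen diagonal lies alone on such a component, and which have one further component, of degree $m$. The class $\bK^{vir}_1(\one)$ is nonzero, and $\bK_1^{vir}$ vanishes on insertions of positive degree. So the first marking of each chosen diagonal receives the insertion $\pt$. An insertion $\one$ is changed to $F$ by capping with the point class of $\BP^1$, which commutes with all terms. As $\bT$ kills products of $\one$, $F$, $\pt$ and $\Delta_S$, all such products are good.

\emph{Step 3: the class $W$.} We may replace $\Delta_S$ by
\[\Delta'=\Delta_S-\one\boxtimes\pt-\pt\boxtimes\one=W\boxtimes F+F\boxtimes W+\Delta_{U^\perp}.\]
With $k=2g-12+\degm(\gamma)$, Lemma~\ref{lem:div} gives
\begin{align*}
p_*\bK_g(\gamma,\Delta')&=m\bK_g(\gamma,W)+\Dq\bK_g(\gamma,F),\\
p_*\bH_g(\gamma,\Delta')&=m\bH_g(\gamma,W)+\Dq\bH_g(\gamma,F)-2k\bK_g(\gamma,F).
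\end{align*}
Since $[\partial,\Dq]=-2k$, the tensor $\gamma\boxtimes W$ is good whenever $\gamma\boxtimes\Delta'$ and $\gamma\boxtimes F$ are good. By induction on the number of factors $W$, all products of $\one$, $F$, $W$, $\pt$ and $\Delta_{U^\perp}$ are good.

\emph{Step 4: arbitrary insertions.} By the first fundamental theorem of invariant theory, these products span the $\mathrm O(U^\perp)$-invariant tensors. Both $\bK_g$ and $\bH_g$ factor through the projection onto the invariants, and this projection preserves $\degm$.
\end{proof}

\section{Rational elliptic surfaces}\label{sec:R}
Let $R\to\BP^1$ be a rational elliptic surface with section $B$ and irreducible fibers. Put $W=B+F/2$ and $\Lambda=\lan B,F\ran^\perp\cong E_8(-1)$, and define $P$, $\Delta_{\BP^1}$ and $\degm$ as before. A class $\beta=mW+kF+v$ with $v\in\Lambda$ is counted with $Q^mq^k\zeta^v$. We write $\DQ=Q\,d/dQ$ and $\CA=\bigoplus_mQ^m\CA_m$. Irreducible curves on $R$ have square at least $-1$, so
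\begin{equation}\label{eq:bound}
\beta^2\geq-m^2\qquad\text{for $\beta$ effective.}
\end{equation}
Genus $0$ invariants in nonzero fiber classes vanish for dimension reasons.

Let $\CN_I$ be the moduli space of possibly disconnected stable curves with markings $I$. We formally allow components of the unstable types $(0,0)$, $(0,1)$, $(0,2)$ and $(1,0)$, each with a point as its moduli space. Gluing is always followed by stabilization.

For descendent insertions $f_i\in H^*(R)[\psi]$, let $Z(f)$ be the pushforward to $\CN_I$ of the disconnected virtual class of $R$. Here and below we omit connected components that have both degree zero over $\BP^1$ and unstable type.

\begin{proposition}\label{prop:R}
Let each $f_i$ be a power of $\psi$ times $\one$, $F$ or $\pt$. The $Q^m$-part of $Z(f)$ has coefficients in $\CJ_m$ of weight $2g-2+\degm(f)$, and
\begin{equation}\label{eq:R}
\partial Z(f)=\xi_*Z(f,\Delta_{\BP^1})-2\sum_iZ(\dots,\psi Pf_i,\dots).
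\end{equation}
\end{proposition}

\subsection{Initial condition}
Write $\lan\cdots\ran_0$ for the series of connected genus $0$ invariants, and $F_\star$ for small quantum multiplication by $F$. Define $\bS=1+\sum_{j\geq1}\bS_j\psi^{-j}$ by $\lan\bS_{j+1}\gamma,\gamma'\ran=\lan\psi^j\gamma,\gamma'\ran_0$, and put
\[r=2[P,\bS_1],\qquad s=\lan F\ran_0=Q\,\theta_{1,0}/\Delta^{1/2}.\]
The evaluation of $s$ is due to Bryan and Leung \cite{BL}.

We need the following part of \cite[Sections 3 and 5.3]{OPi19}. The primary series $\lan\gamma\ran_0$ lie in $\CA$ and have weight $-2+\degm(\gamma)$. They satisfy the numerical anomaly equation, which for three markings reads
\begin{equation}\label{eq:three}
\partial\lan\gamma_1,\gamma_2,\gamma_3\ran_0=\sum_i\lan\dots,2P\bS_1\gamma_i-2\psi P\gamma_i,\dots\ran_0=\sum_i\lan\dots,r\gamma_i,\dots\ran_0.
\end{equation}
The second equality is the topological recursion relation.

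The operator $P$ is self-adjoint, $r$ is skew-adjoint, $P\one=r\one=0$, and $rF=2s\one$. The quantum differential equation is $\psi\,\DQ\bS=F_\star\bS-\bS\,(F\cup)$. Together with \eqref{eq:three} and $[P,F\cup]=0$ it gives
\begin{equation}\label{eq:Fstar}
\partial F_\star=2s+[F_\star,r],\qquad\DQ r=2[P,F_\star].
\end{equation}
We claim that
\begin{equation}\label{eq:S}
\partial\bS+(r-2\psi P)\bS=\bS\,(2s/\psi-2\psi P).
\end{equation}
By \eqref{eq:Fstar} and $\DQ s=s$, the difference of the two sides solves the quantum differential equation. It contains only negative powers of $\psi$ and vanishes at $Q=0$. Hence it is zero, by induction on the power of $\psi^{-1}$.

\subsection{Semisimplicity}
Let $\fd\in\CA$ be the discriminant of the characteristic polynomial of $F_\star$. It is homogeneous in $Q$ and has weight $0$. By \eqref{eq:Fstar} we have $\partial\fd=0$. It is elliptic, because translations by sections are automorphisms of $R$ that fix $F$.

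\begin{lemma}\label{lem:disc}
For every $\tau_0\in\BH$ the function $\fd(\tau_0,\cdot)$ is not identically zero.
\end{lemma}
\begin{proof}
Choose $z_0$ with $\theta_{1,0}(\tau_0,z_0)\neq0$. Let $y_1=W$ and $y_2=\pt$, and let $y_3,\dots,y_{12}$ be a basis of the span of $\one$, $F$ and $\Lambda$. Let $x_i$ be the dual flat coordinates, centered at the point $Q=1$, $\tau=\tau_0$, $z=z_0$ of the small phase space. The genus $0$ potential is a power series in $x_2$ with holomorphic coefficients, so it defines the big quantum ring $\CQ=\BC[[x]][y]/\mathfrak a$.

By Bayer's theorem \cite{Ba} for blow-ups of $\BP^2$, the ring $\CQ$ is generically semisimple. Hence it is reduced. The ideal $\mathfrak a$ is closed under the Poisson bracket with $\{y_i,x_j\}=\delta_{ij}$, as for every Frobenius manifold \cite{HMT}.

At $x=0$ and modulo the span of $y_3,\dots,y_{12}$, we have $F\star F\equiv sW$ with $s\neq0$. For $v\in\Lambda$, the coefficient of $\pt$ in $v\star v$ is $v^2$. By Nakayama's lemma, $y_3,\dots,y_{12}$ generate $\CQ$ over $\BC[[x]]$. Thus $\mathfrak a$ contains elements $y_i-h_i(x,y_3,\dots,y_{12})$ for $i=1,2$. Brackets with them are derivations $\eta_1,\eta_2$ of $\CQ$ with $\eta_i(x_j)=\delta_{ij}$ for $j=1,2$.

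The map $a\mapsto\sum_n(-x_1)^n\eta_1^n(a)/n!$ induces a ring-theoretic section of $\CQ\to\CQ/x_1$. So $\CQ/x_1$ is reduced. The derivation $\eta_2$ descends to it, and the same argument shows that $\CQ/(x_1,x_2)$ is reduced.

Therefore $\CQ$ is semisimple at the generic point of $\{x_1=x_2=0\}$. There the differentials $du_i$ of the eigenvalues of the Euler multiplication are the twelve characters of the algebra. If $u_i=u_j$ held along this locus for some $i\neq j$, two distinct characters would agree on the generators $y_3,\dots,y_{12}$. So the $u_i$ are distinct. On this locus the Euler multiplication is $F_\star$ plus a scalar.
\end{proof}

\subsection{Higher genus}
Let $\Omega_{g,n}(\gamma)\in H^*(\mgn)$ be the cohomological field theory (CohFT) of $R$. It is \emph{homogeneous} in the following sense. The class $\Omega_{g,n}(\gamma)$ has complex degree $2g-2+\deg(\gamma)$ when $Q$ has degree one, and
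\begin{equation}\label{eq:hom}
p_*\Omega_{g,n+1}(\gamma,F)=\DQ\Omega_{g,n}(\gamma).
\end{equation}

By Teleman's theorem \cite{Te}, see also \cite{PPZ}, a homogeneous semisimple CohFT with unit is determined by $\Omega_{0,3}$. It is the Givental transform of its degree zero part by the matrix $\sum R_j\psi^j$ with $R_0=1$ and $[R_{j+1},F_\star]=(j+\mu)R_j$, where $\mu$ is the grading operator. Our coefficient fields embed abstractly in $\BC$, so the theorem applies to them. The idempotents, their inverse norms and the $R_j$ are defined over the ring obtained from $\CA[\fd^{-1}]$ by adjoining the eigenvalues of $F_\star$. The resulting formula is symmetric in the eigenvalues. Hence $\Omega$ has coefficients in $\CA[\fd^{-1}]$.

Let $t\in\BC^*$ act on this ring by $t^k$ in weight $k$. The transform of $\Omega$ and the collection $t^{2g-2+\degm(\gamma)}\Omega_{g,n}(\gamma)$ are homogeneous CohFTs with the same three-point function. So they agree, and $\Omega_{g,n}(\gamma)$ has weight $2g-2+\degm(\gamma)$.

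Let $\mathsf B\Omega$ be the sum of the pushforwards of $\Omega_{g-1,n+2}(\gamma,\Delta_{\BP^1})$ and of $(\Omega\boxtimes\Omega)(\gamma,\Delta_{\BP^1})$ over all ordered stable splittings. Put
\[(\bL\Omega)(\gamma)=(\mathsf B\Omega)(\gamma)+\sum_i\Omega(\dots,(r-2\psi_iP)\gamma_i,\dots).\]

\begin{lemma}\label{lem:anc}
We have $\partial\Omega=\bL\Omega$.
\end{lemma}
\begin{proof}
The operator $\bL$ is the infinitesimal Givental action of $2\psi P-r$; compare \cite[Appendix A]{OPi19}. This element is infinitesimally symplectic and kills the unit. Let $\bL_\epsilon$ be obtained by replacing $r$ with $e^{\epsilon\partial}r$. Let $\Omega^\epsilon$ be the formal solution of $d\Omega^\epsilon/d\epsilon=\bL_\epsilon\Omega^\epsilon$ with $\Omega^0=\Omega$. It is a Givental transform of $\Omega$, hence a CohFT with unit $\one$. By \eqref{eq:three} it has the same three-point function as $e^{\epsilon\partial}\Omega$.

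We check that $\Omega^\epsilon$ is homogeneous. The operator $\bL_\epsilon$ preserves the degree condition. Let $\mathsf N^\epsilon$ be the difference of the two sides of \eqref{eq:hom} for $\Omega^\epsilon$. Pushing forward $(\bL_\epsilon\Omega^\epsilon)(\gamma,F)$ as in Lemma~\ref{lem:div}(i) and (ii), we find that $d\mathsf N^\epsilon/d\epsilon$ is an expression linear in $\mathsf N^\epsilon$ plus
\[\sum_i\Omega^\epsilon\big(\dots,e^{\epsilon\partial}(2[P,F_\star]-\DQ r)\gamma_i,\dots\big).\]
The last marking contributes nothing, since $PF=0$ and $rF$ is a multiple of $\one$. The displayed sum vanishes by \eqref{eq:Fstar}, so $\mathsf N^\epsilon=0$. Teleman's theorem now gives $\Omega^\epsilon=e^{\epsilon\partial}\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:R}]
By the Leibniz rule it suffices to treat connected domains. Suppose first that $(g,n)$ is stable. Let $\CS f=[\bS f]_+$ be the part with nonnegative powers of $\psi$. By \cite{KM} we have $Z(f)=\Omega(\CS f_1,\dots,\CS f_n)$, which gives the weight.

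On the right of \eqref{eq:R}, the stable splittings and the nonseparating node give $(\mathsf B\Omega)(\CS f)$. The splittings with a component of type $(0,2)$, those with a component of type $(0,1)$, and the last term give $\sum_iZ(\dots,\mathsf Ef_i,\dots)$, where, in this order,
\[\mathsf Ef=2P[\bS f]_{\psi^{-1}}+2s[f/\psi]_+-2\psi Pf.\]
The middle term uses the string equation. Applying \eqref{eq:S} to $f$ and taking nonnegative powers of $\psi$ yields
\[(\partial\CS)f+(r-2\psi P)\CS f=\CS\,\mathsf Ef.\]
So \eqref{eq:R} follows from Lemma~\ref{lem:anc}.

Both sides of \eqref{eq:R} satisfy the descendent divisor equation for $F$, because the corrections (i) and (ii) of Lemma~\ref{lem:div} cancel for $D=F$. Adding insertions $F$ therefore reduces the unstable types, which have positive degree, to the stable ones.

Finally, the insertions $\one$, $F$ and $\pt$ are invariant under translation by sections, so the $Q^m$-part of $Z(f)$ is elliptic of index $m$. By \eqref{eq:R} the same holds for all $\partial^jZ(f)$. Apply Lemma~\ref{lem:divide} to a power of $\fd$, using Lemma~\ref{lem:disc}.
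\end{proof}

\section{Relative classes}\label{sec:rel}
Fix the degree $m\geq1$ and a smooth fiber $E\subset R$, and set $Q=1$.

\subsection{States}
Enlarge $\CM_I$ by allowing components of degree zero and unstable type, each with moduli space $\BP^1$. Gluing followed by stabilization is then always defined and associative, and $\bG$ extends. Let $\rho\colon\CM_I\to\CN_I$ be the forgetful map.

We use two kinds of markings. A \emph{free} marking carries the insertion $\one$. A \emph{pinned} marking is constrained to a given fiber isomorphic to $E$, and its position in $E$ is recorded. A class with free markings $I$ and pinned markings $J$ thus lives on $\CN_{I\sqcup J}\times E^J$, or on the locus in $\CM_{I\sqcup J}\times E^J$ where $J$ lies over the given points. A series of classes has \emph{natural weight} if its part of genus $g$ and of degree $i$ in $H_i(E^J)$ has weight $2g-2+i$.

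If $Y$ and $Y'$ share a set $J$ of pinned markings, $Y\circ Y'$ is obtained by gluing the curves along $J$ and applying the intersection pairing of $E^J$. When $Y$ lives on $\CM$ and $Y'$ on $\CN$, the whole curve of $Y'$ is mapped to the point over which $J$ is pinned. Composition preserves natural weight.

Our classes come in families $Y(I)$ indexed by the set of free markings. In a composition we always sum over the distributions of $I$ among the factors. We write $(\bG Y)(I)=\bG\big(Y(I\sqcup\{a,b\})\big)$.

A \emph{state} is a collection $Y=(Y_\mu)$ indexed by ordered partitions $\mu$ of $m$, where $Y_\mu$ is a class on $\CN$ with $l(\mu)$ pinned \emph{relative} markings and possibly other markings. It is required to be equivariant under reordering. Put
\[\lan Y,Y'\ran=\sum_\mu\frac{\prod_i\mu_i}{l(\mu)!}\,Y_\mu\circ Y'_\mu.\]
Let $\lan Y\mid Y'\ran$ be the class on $\CM$ obtained by gluing $Y$ over $0$ and $Y'$ over $\infty$, with the same factors, to the disconnected class of $\BP^1\times E$ relative to these two fibers.

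Let $\bZ$ be the state defined by relative stable maps to $(R,E)$. For a sequence $\nu$ of positive integers, let $\bC_\nu$ be the state of $\BP^1\times E$ relative to one fiber, with $l(\nu)$ markings pinned to another fiber and carrying $\prod_j\psi_j^{\nu_j-1}$. The variable $q$ counts the degree over $E$. Li's degeneration formula \cite{Li} gives the following.
\begin{enumerate}[label=(D\arabic*)]
\item $\lan\bC_\nu\mid\bC_{\nu'}\ran$ is the absolute class of $\BP^1\times E$ on $\CM$, with descendents pinned over $0$ and $\infty$.
\item $\rho_*\lan Y\mid\bC_\nu\ran=\lan Y,\bC_\nu\ran$ for every state $Y$.
\item $\lan\bZ,\bC_\nu\ran$ is the absolute class of $R$ on $\CN$, with descendents pinned to $E$.
\end{enumerate}
In (D3), pairing with a class of $H^*(E)$ amounts to inserting its pushforward to $R$, which is $F$, $0$ or $\pt$ according to the degree. So Proposition~\ref{prop:R} applies to these classes.

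By the product formula \cite{LQ}, the state $\bC_\nu$ is a relative class of $\BP^1$ capped with the Gromov--Witten classes of $E$. By \cite[Theorem 2 and Corollary 1]{OPi18} it has quasimodular coefficients of level one and natural weight.

\subsection{Relative versus absolute}
\begin{lemma}\label{lem:invert}
Let $Y$ be a state.
\begin{enumerate}[label=(\roman*)]
\item If all $\lan Y,\bC_\nu\ran$ vanish, then $Y=0$. If they all have natural weight and coefficients in $\CJ_m$, then so does $Y$.
\item If $Y$ has natural weight and coefficients in $\CJ_m$, then $Y=\sum_{|\nu|\leq m}\bC_\nu\circ c_\nu$ for classes $c_\nu$ with the same properties.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_\nu$ be the part of $\bC_\nu$ without free markings. By induction on the number of free markings, it suffices to prove the lemma with $C_\nu$ in place of $\bC_\nu$.

For $|\nu|\leq m$ define a state $T_\nu$ as follows. For each $j$ take a component of type $(0,2)$, with the diagonal class of $E^2$, that joins the $j$-th pinned marking to a relative marking of multiplicity $\nu_j$. Add $m-|\nu|$ components of type $(0,1)$, each with a relative marking of multiplicity one and the class $[E]$. Sum over all orderings of the relative markings. Then
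\[Y=\sum_{|\mu|=m}\frac1{l(\mu)!}T_\mu\circ Y_\mu,\qquad\lan Y,T_\mu\ran=\Big(\prod_i\mu_i\Big)Y_\mu.\]
So it suffices to write $C_\nu=\sum_{\nu'}T_{\nu'}\circ M_{\nu'\nu}$ with a matrix $M$ that is invertible among matrices of quasimodular classes of natural weight.

For a marked curve put $\chi=2g-2+n$. Define the \emph{excess} of a term of $C_\nu$ or $T_\nu$ to be $\chi+m-|\nu|$, and that of a term of $M_{\nu'\nu}$ to be $\chi+|\nu'|-|\nu|$. Excess is additive under composition, and $T_\nu$ has excess zero. The excess of a term of $C_\nu$ is the dimension of its $\BP^1$-factor in the product formula. It is therefore nonnegative, and each value occurs for finitely many topological types. We expand the terms of positive excess in the $T_\mu$ with $|\mu|=m$.

Consider a nonzero term of excess zero. The $\BP^1$-factor of each connected component has dimension zero. The classes of $E$ have no part in $H^0(\mgn)$ for $g\geq1$, so all components are rational. A rational component of degree zero would have at least three markings pinned to one fiber, and contributes zero. So every component has $l\geq1$ relative markings, and its dimension condition reads
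\[\sum(\mu_i-1)+2(l-1)=\sum(\nu_j-1),\]
with both sums taken over the markings of that component.

Order sequences lexicographically by the pair $\big(\sum(\nu_j-1),\,l(\nu)\big)$. If some component has $l>1$, the term factors through $T_\mu$ with $\mu<\nu$. Otherwise the components with no marking from $\nu$ have degree one, and the term factors through $T_{\nu'}$, where $\nu'$ lists the degrees of the other components. We have $\nu'<\nu$ unless each of those components has exactly one marking from $\nu$. The remaining terms add up to a nonzero multiple of $T_\nu$, because the genus $0$ invariant of $\BP^1$ with a point descendent $\psi^{d-1}$ and relative profile $(d)$ is $1/d!$ \cite{OkP}.

Thus the excess zero part of $M$ is triangular with nonzero scalars on the diagonal. The inverse of $M$ is a geometric series, which is finite in each excess.
\end{proof}

By (D3), Proposition~\ref{prop:R} and the lemma, we can write
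\begin{equation}\label{eq:c}
\bZ=\sum_{|\nu|\leq m}\bC_\nu\circ c_\nu,
\end{equation}
where the $c_\nu$ have natural weight and coefficients in $\CJ_m$.

\subsection{Gluing with a translation}
Let $\bA$ be the operator on $H_*(E^l)$ that takes the product with $[E]$ and pushes forward along the diagonal translation action $E\times E^l\to E^l$. It acts on states through the relative markings. Let $\bZ_1$ and $\bZ_2$ be two copies of $\bZ$ with independent elliptic variables and the same $q$. Put
\[\bY=\lan\bZ_1\mid\bA\bZ_2\ran.\]

\begin{proposition}\label{prop:Y}
The series $\bY$ has coefficients of weight $2g-4$ in the space $\CJ_m$ for $E_8(-1)^{\oplus2}$, and $\partial\bY=\bG\bY$.
\end{proposition}
\begin{proof}
For a pinned marking $j$, let $P_j$ be the Pontryagin product with the $j$-th factor of $E^J$. It is the transpose of $\gamma\mapsto(\int_E\gamma)\one$. Put $\bC'_\nu=-2\sum_jP_j\bC_{\nu+e_j}$, where $e_j$ is the $j$-th unit vector. By \cite[Corollaries 1 and 2]{OPi18}, the classes of $\BP^1\times E$ on $\CM$ have natural weight and satisfy the analogue of \eqref{eq:disc}. By (D1) this says
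\begin{equation}\label{eq:X}
(\partial-\bG)\lan\bC_\nu\mid\bC_{\nu'}\ran=\lan\bC'_\nu\mid\bC_{\nu'}\ran+\lan\bC_\nu\mid\bC'_{\nu'}\ran.
\end{equation}

Now apply $\bG$ to the composition of $\lan\bC_\nu\mid\bC_{\nu'}\ran$ with $c_\nu$. There are three cases for the two extra markings. If both lie on the first factor, we obtain the term with $\bG$ in \eqref{eq:X}. If both lie on $c_\nu$, their evaluation maps to $\BP^1$ are constant and the Gysin pullback vanishes. If exactly one lies on $c_\nu$, the Gysin pullback pins the other one over $0$. Let $c_\nu^+(I)=c_\nu(I\sqcup\{b\})\times[E]$, with $b$ now regarded as pinned, and define the state
\[\Theta=\sum_\nu\Big(\bC'_\nu\circ c_\nu+\bC_\nu\circ\partial c_\nu-2\,\bC_{(\nu,1)}\circ c_\nu^+\Big).\]
Then \eqref{eq:c} and \eqref{eq:X} give
\begin{equation}\label{eq:ZC}
(\partial-\bG)\lan\bZ\mid\bC_{\nu'}\ran=\lan\Theta\mid\bC_{\nu'}\ran+\lan\bZ\mid\bC'_{\nu'}\ran.
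\end{equation}

Push \eqref{eq:ZC} forward by $\rho$. The operator $\bG$ becomes $\xi_*$ with the insertion $\Delta_{\BP^1}$. Its insertion $F$ can be represented by one more marking pinned over $\infty$. By (D2) and (D3) the result is equation \eqref{eq:R} with the additional term $\lan\Theta,\bC_{\nu'}\ran$. That term therefore vanishes for all $\nu'$, and Lemma~\ref{lem:invert}(i) gives $\Theta=0$.

The relative virtual classes of $\BP^1\times E$ are translation invariant. So applying $\bA$ to the relative markings of $\bC_{\nu'}$ is the same as applying it to the other pinned markings. There it is a Pontryagin product with an even class, and it commutes with each $P_j$. Hence \eqref{eq:ZC} implies
\[(\partial-\bG)\lan\bZ_1\mid\bA\bC_{\nu'}\ran=\lan\bZ_1\mid\bA\bC'_{\nu'}\ran.\]
Compose over $\infty$ with the classes $c_{\nu'}$ of $\bZ_2$. The same three cases give
\[(\partial-\bG)\bY=\lan\bZ_1\mid\bA\Theta_2\ran=0,\]
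where $\Theta_2$ is the copy of $\Theta$ belonging to $\bZ_2$.

Finally, \eqref{eq:c} expresses $\bY$ as a composition of classes of natural weight with one application of $\bA$. Since $\bA$ raises the homological degree on $E^J$ by two, the weight is $2g-2-2$.
\end{proof}

\section{Degeneration formula}\label{sec:deg}
We first list the series $\bK^\bullet(\one,\dots,\one)$ that occur in degree $m$. Choose an integral isotropic class $W_0$ with $\lan W_0,F\ran=1$. Write $\beta_0=mW_0+kF+w$, with $w$ in the even unimodular lattice $\lan W_0,F\ran^\perp$ of signature $(2,18)$. Eichler transvections fix $F$ and change $w$ by arbitrary multiples of $m$. So we may take $w=dw'$ with $d\mid m$ and $w'$ primitive.

By Eichler's criterion, $w'$ is equivalent to the vector $(1,j)$ in a hyperbolic plane, where $j=w'^2/2$. A further transvection changes $j$ by $m/d$. By Lemma~\ref{lem:mon}, the series with unit insertions depends only on $d$ and on $j$ modulo $m/d$. We denote it by $\bK^\bullet[d,j]$. For $\beta_0=mB$ it is $\bK^\bullet[m,0]$.

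Let $\bh_{(v_1,v_2)}$ be the theta coefficients of $\bY$. Write $o(x)$ for the order of a torsion point $x\in E$.

\begin{theorem}\label{thm:deg}
Let $d\mid m$, and let $v\in E_8(-1)$ be primitive with $v^2<-2$. Then
\[\bh_{(dv,0)}=\Big(\frac md\Big)^2\sum_{x\in E[d]}\bK^\bullet\Big[\frac d{o(x)},\ o(x)^2\,\frac{v^2}2\Big].\]
\end{theorem}

We use two standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item Let $T$ be a smooth surface, $M\to T$ a proper map with image in a smooth curve $N$, and $Z$ a cycle on $M$. If a smooth curve $C\subset T$ meets $N$ transversally at $x$, the part of $C^!Z$ over $x$ is the Gysin pullback of $Z$ along $x\hookrightarrow N$. In particular it does not depend on $C$, and its pushforward to the homology of a fixed space is locally constant in $x$.
\item Consider a one-parameter family of K3 surfaces along which the period of $\beta$ has a simple zero. The contribution of that zero to the virtual class of stable maps to the fibers, with obstruction theory relative to the parameter, is the reduced class \cite{MP13,KT}.
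\end{enumerate}

\begin{proof}
For a homomorphism $\alpha\colon E_8(-1)\to E$ that kills no root, there is a rational elliptic surface $R_\alpha\supset E$ with section and irreducible fibers, on which the restriction map $E_8(-1)\to\operatorname{Pic}^0(E)=E$ is $\alpha$. It is obtained by blowing up nine points of a plane model of $E$. These surfaces form a connected family, so we may use any two of them, $R_i=R_{\alpha_i}$, to compute $\bZ_1$ and $\bZ_2$.

\emph{Step 1: connected domains.} By the degeneration formula, gluing $\bZ_1$ to the middle piece $\BP^1\times E$ gives the class of $(R_1,E)$ on $\CM$. So $\bY$ is the pushforward of the following cycle. Take triples $(f_1,f_2,t)$, where $f_i$ is a relative stable map to $(R_i,E)$ of profile $\mu$ and $t\in E$. Impose $x_i=y_i+t$ on their relative points by Gysin pullback, and sum with the factors $\prod\mu_i/l(\mu)!$.

If $v_i$ is the $E_8$-part of the class of $f_i$, then $\sum\mu_ix_i=\alpha_1(v_1)$ and $\sum\mu_iy_i=\alpha_2(v_2)$. Hence
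\begin{equation}\label{eq:abel}
mt=\alpha_1(v_1)-\alpha_2(v_2).
\end{equation}
Each connected component of the glued curve satisfies the same relation with its own degree and classes. Record the parameter $t$. A component of positive degree then contributes a multiple of the point class of $E$. A component of degree zero contributes $\bK^{vir}\times[E]$, by the ordinary degeneration formula for $S\rightsquigarrow R_1\cup_ER_2$. The contributions multiply in the intersection ring of $E$, so exactly one component has positive degree. It therefore suffices to prove the formula for connected domains. We fix the genus, the markings, the total exponent $k$ of $q$, and $(v_1,v_2)=(dv,0)$.

\emph{Step 2: removing the translation.} No root is proportional to $v$, so we can choose $\alpha_0$ that kills $v$ and no root. Choose $v^*$ with $\lan v^*,v\ran=1$ and put $\alpha_u=\alpha_0+\lan v^*,\cdot\ran u$. Let $u$ vary in a Zariski open set $T_0\subset E$ that contains $E[d]$ and over which $R_{\alpha_u}\to\BP^1$ is defined.

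The construction of Step 1 for $R_1=R_{\alpha_u}$ gives a cycle over the surface $E\times T_0$. By \eqref{eq:abel} it is supported over $\{mt=du\}$. This locus is the disjoint union of the connected smooth curves
\[N_x=\{u=(m/d)t+x\},\qquad x\in E[d].\]
The curve $\{u=0\}$ meets $N_x$ transversally in $(m/d)^2$ points. The curve $\{t=0\}$ meets it transversally in the single point $u=x$. By (F1), the coefficient of $q^k\zeta^{(dv,0)}$ in $\bY$ is $(m/d)^2\sum_xz_x$, where $z_x$ is the contribution of $u=x$ to the glued class of the family $R_{\alpha_u}\cup_ER_2$.

\emph{Step 3: smoothing.} Near $u=x$, choose Weierstrass coefficients $a_i(\lambda),b_i(\lambda)$ for $R_{\alpha_u}$ and $R_2$ that give the same equation of $E$ at $\lambda=0$. On the curve $\lambda\lambda'=\epsilon$ in $\BP^1\times\BP^1$, the coefficients
\[a_1(\lambda)+a_2(\lambda')-a_1(0),\qquad b_1(\lambda)+b_2(\lambda')-b_1(0)\]
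define a projective family over the $(u,\epsilon)$-plane with smooth total space. For $\epsilon=0$ the fiber is $R_{\alpha_u}\cup_ER_2$. For small $\epsilon\neq0$ it is an elliptic K3 surface with section. We map the family to $\BP^1$ by $1/\lambda$.

We recall the periods of this type II degeneration \cite{Fr,CM}. The vanishing cycles form a primitive isotropic sublattice $V\subset U^\perp$ of rank two. With $V^\perp$ taken inside $U^\perp$, specialization identifies $V^\perp/V$ with $E_8(-1)^{\oplus2}$. The periods over $V^\perp$ of a generator of the relative canonical bundle extend holomorphically to $\epsilon=0$. After normalization they identify $E$ with $\BC/V$ there, and the period of a lift of $(v,0)$ is $\alpha_u(v)=u$ modulo $V$.

Fix such a lift $\tilde v$, and let $\tilde x\in\BC$ be its period at $(u,\epsilon)=(x,0)$. The classes that specialize to our curve class are
\[\beta_y=mW+kF+d\tilde v+y,\qquad y\in V.\]
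Near $(x,0)$ only the period of $\beta_y$ with $y=-d\tilde x$ has zeros. Its $u$-derivative is nonzero, so its zero locus is a smooth curve $N$ transversal to the lines $\epsilon=\mathrm{const}$.

The moduli space of stable maps to the expanded fibers of the family is supported over $N$. For $\epsilon=0$ this follows from \eqref{eq:abel}. Restrict its virtual class to a line $\epsilon=\mathrm{const}$. For $\epsilon=0$, Li's formula, applied over the parameter $u$, gives $z_x$. For $\epsilon\neq0$, (F2) gives $\bK_{g,\beta_y}(\one,\dots,\one)$. By (F1) the two classes agree.

The order of $y$ in $V/dV$ is $o(x)$, and $V\oplus\BZ\tilde v$ is a primitive sublattice. So $d\tilde v+y$ is $d/o(x)$ times a primitive vector of square $o(x)^2v^2$. Finally, $\beta_y^2/2m=k+(dv)^2/2m$ is the exponent of $q$ in the theta coefficient.
\end{proof}

\section{Proof of Theorems \ref{thm:qmod}, \ref{thm:hae} and \ref{thm:general}}\label{sec:proof}
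\subsection{Proof of Theorem \ref{thm:general}}
The exponents of $q$ in the theta coefficients of $\bY$ are $(\beta_1^2+\beta_2^2)/2m$, where $\beta_i$ is effective of degree $m$ on $R_i$. By \eqref{eq:bound} they are at least $-m$. Since $\partial\bY=\bG\bY$, the same bound holds for every $\partial^j\bY$. By Proposition~\ref{prop:Y} and Lemma~\ref{lem:theta}(i), each theta coefficient $\bh$ has coefficients of weight $2g-12$ in $\Delta^{-m}\QMod(\Gamma(m))$ and satisfies $\partial\bh=\bG\bh$.

The lattice $E_8$ represents every positive even integer primitively. Given $d\mid m$ and $j$, we can therefore choose $v$ as in Theorem~\ref{thm:deg} with $v^2/2\equiv j$ modulo $m/d$. The term $x=0$ of that theorem is $(m/d)^2\bK^\bullet[d,j]$, and all other terms have a smaller first index. By induction on $d$, each $\bK^\bullet[d,j]$ is a rational linear combination of the $\bh$, with coefficients independent of the genus and the markings. So the hypothesis of Proposition~\ref{prop:reduce} holds with $\Gamma=\Gamma(m)$. \qed

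\subsection{Proof of Theorems \ref{thm:qmod} and \ref{thm:hae}}
It remains to show that $\bK^\bullet[m,0]$ has level $\Gamma_0(m)$. If $v^2/2\equiv0$ modulo $m/d$, Theorem~\ref{thm:deg} reads
\begin{equation}\label{eq:iso}
\bh_{(dv,0)}=\Big(\frac md\Big)^2\sum_{x\in E[d]}\bK^\bullet\big[d/o(x),0\big].
\end{equation}
The right side does not depend on $v$. For $a$ prime to $m$, the vector $av$ is congruent modulo $m/d$ to another primitive vector of this kind. Hence $\bh_{(adv,0)}=\bh_{(dv,0)}$. Also $(dv)^2\equiv0$ modulo $2m$. By Lemma~\ref{lem:theta}(ii), the series \eqref{eq:iso} has coefficients in $\Delta^{-m}\QMod(\Gamma_0(m))$. By induction on $d$, so does each $\bK^\bullet[d,0]$. Now apply Proposition~\ref{prop:reduce} with $\Gamma=\Gamma_0(m)$. \qed

\section{Example}\label{sec:ex}
We compute $\bK_{1,1}(\emptyset)$ on $\Mbar_{1,0}(\BP^1,1)=\Mbar_{1,1}\times\BP^1$. By Theorem~\ref{thm:qmod} it is a constant class times $C_2/\Delta$. The Yau--Zaslow formula gives $\bK_{0,1}(\emptyset)=1/\Delta$, and the first two terms of \eqref{eq:H} then give
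\[\bK_{1,1}(\emptyset)=\frac{C_2}{\Delta}\Big([\mathrm{pt}\times\BP^1]+48\,[\Mbar_{1,1}\times\mathrm{pt}]\Big).\]
Integrating $-\lambda_1$ yields $E_2/(12\Delta)$, the genus one case of the Katz--Klemm--Vafa formula. Pulling back along $\Mbar_{0,3}\to\Mbar_{1,1}$ yields $48C_2/\Delta=2\Dq(1/\Delta)$, the genus zero series with a diagonal insertion.

\end{document}
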